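# Free energy expansions of planar Coulomb gases with arbitrary analytic conformal singularities

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the determinantal Coulomb gas in a potential $V$ whose equilibrium density $\Delta V$ vanishes in the interior of the droplet. For real-analytic $V$ the zero set may contain degenerate points and singular curves of any type. We prove that the free energy has a complete asymptotic expansion in rational powers of $n$ and powers of $\log n$. The anomalous term created by the zeros is asymptotic to $\mathcal C n^\theta$ or to $\mathcal C\log n$, with an explicit constant $\mathcal C>0$. The exponent $\theta$ is read off from the Puiseux roots of $\Delta V$, and its possible values are exactly the rational numbers in $(0,1/4]$. For smooth densities with zeros of finite order, we express the anomalous term as a local heat kernel integral, determine its order of magnitude, and prove that it always tends to $+\infty$.

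## 1. Introduction and results

Write $dA=d^2z/\pi$ and $\Delta=\partial\bar\partial=\frac14\nabla^2$. The planar Coulomb gas at $\beta=2$ has partition function
$$Z_n(V)=\int_{\mathbb C^n}\prod_{j<k}|z_j-z_k|^2\prod_{j=1}^n e^{-nV(z_j)}\,dA(z_j).$$
Let $d\sigma=\Delta V\,\mathbf 1_S\,dA$ be the equilibrium measure, $S$ the droplet, and $I_V$ the minimal weighted logarithmic energy. Let $\check V(z)=\int\log|z-w|^2d\sigma(w)+\text{const}$, normalised so that $\check V=V$ on $S$. We assume the following.

- **(A1)** $V\in C^2(\mathbb C)$ and $\liminf_{z\to\infty}V(z)/\log|z|^2>1$.
- **(A2)** $S$ is connected and bounded by finitely many disjoint regular real-analytic Jordan curves, and $V>\check V$ off $S$.
- **(A3)** $V$ is smooth near $S$. Near $\partial S$ it is real-analytic and $\Delta V>0$.

The set of *conformal singularities* is $\Sigma=\{z\in S:\Delta V(z)=0\}$. We define $\mathcal H_n=\mathcal H_n[V]$ by
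$$
\begin{aligned}
\log Z_n(V)={}&-I_Vn^2+\tfrac12n\log n+\Big(\tfrac{\log 2\pi}2-1-\tfrac12\int\log\Delta V\,d\sigma\Big)n\\
&+\tfrac{6-\chi}{12}\log n+\chi\,\zeta'(-1)+\tfrac{\log2\pi}2+\mathcal F_\partial+\mathcal H_n .
\end{aligned}\tag{1.1}
$$
Here $\chi$ is the Euler characteristic of $S$ and, with $\varphi=\frac12\log\Delta V$,
$$\mathcal F_\partial=\frac{\mathcal L[S]}{24}-\int_{\partial S}\Big(\frac{\mathsf k\varphi}{12\pi}+\frac{\varphi\,\partial_{\mathsf n}\varphi^H}{8\pi}+\frac{\partial_{\mathsf n}\varphi}{16\pi}\Big)ds .$$
In this formula $\mathsf k$ is the curvature, $\mathsf n$ the outward normal, $\varphi^H$ the bounded harmonic extension of $\varphi$ to $\mathbb C\setminus S$, and $\mathcal L[S]$ the Liouville action of [BHWY, (1.11)]. We only use that $\mathcal F_\partial$ is determined by $S$ and the derivatives of $V$ of order at most three on $\partial S$.

The first line of (1.1) goes back to Leblé and Serfaty [LS]. The next terms were predicted in [JMP, ZW] and established for radial potentials in [BKS, ACC]. Recently Byun, Hedenmalm, Wennman and Yoo settled the regular case [BHWY, Theorem 1.1]: *if (A1)–(A3) hold, $V$ is real-analytic near $S$ and $\Sigma=\emptyset$, then there is an asymptotic expansion*
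$$\mathcal H_n\sim\frac1{48}\int_S|\nabla\log\Delta V|^2dA+\sum_{j\ge1}c_jn^{-j}.\tag{1.2}$$

When $\Sigma\ne\emptyset$ this integral diverges, and two kinds of examples show what can replace it.

- **(Lemniscate ensembles)** For $V=|z|^{2d}-t(z^d+\bar z^d)$ with $t<1/\sqrt d$, Byun [B] found the extra term $\frac{(d-1)^2}{12d}\log n$. He conjectured the same term for any zero of order $2d-2$, and recorded the expectation that $\mathcal H_n\to\infty$ in the presence of conformal singularities.
- **(Birth of a gap)** For radial $V$ whose density has a double zero along a circle, Allard and Lahiry [AL] found a term of order $n^{1/4}$.

Both computations rely on symmetry. The purpose of this paper is to describe $\mathcal H_n$ for every real-analytic singularity in the bulk.

We first define the exponent. Suppose that $\Delta V$ is analytic near $p\in\Sigma$ and vanishes there to order $m$. Choose Euclidean coordinates $(x,y)$ centred at $p$ with $\partial_y^m\Delta V(p)\neq0$. For small $x>0$,
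$$\Delta V=u(x,y)\prod_{j=1}^m\big(y-y_j(x)\big),\qquad u(0,0)>0,\tag{1.3}$$
where the $y_j(x)=O(x)$ are convergent Puiseux series. A rotation by $\pi$ gives a second list of roots, describing the side $x<0$. Both lists are always included. Put
$$\kappa_j=\operatorname{ord}\operatorname{Im}y_j\in[1,\infty],\qquad \kappa_{ij}=\operatorname{ord}(y_i-y_j),\qquad \nu_j=\sum_{i=1}^m\min(\kappa_j,\kappa_{ij}),$$
and
$$\theta_j=\begin{cases}\dfrac{\kappa_j-1}{2\kappa_j+\nu_j}&\text{if $y_j$ is not real},\\[2mm] \dfrac1{m_j+2}&\text{if $y_j$ is real of multiplicity $m_j$},\end{cases}\qquad\quad \theta=\max_{p\in\Sigma}\max_j\theta_j .\tag{1.4}$$

Next we define the ingredients of the constant. For a nonconstant polynomial $P\ge0$ on $\mathbb R$, take $W''=4P$ and set
$$\tau(P)=\int_{\mathbb R}P(x)\log\bigg(\sqrt{\frac{2P(x)}\pi}\int_{\mathbb R}e^{-W(u)+W(x)+W'(x)(u-x)}du\bigg)dx.\tag{1.5}$$
If $1<\kappa_j<\infty$, parametrise the graph of $\operatorname{Re}y_j$ by arclength as $\Gamma(v)$, with $\Gamma(0)=p$ and unit normal $N(v)$. By (1.3),
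$$P_j(\eta)=\lim_{v\to0}v^{-\nu_j}\Delta V\big(\Gamma(v)+v^{\kappa_j}\eta N(v)\big)$$
is a nonconstant nonnegative polynomial. Two non-real roots in the same list with $\theta_i=\theta_j=\theta$ are called *equivalent* if $\kappa_{ij}\ge\kappa_j$.

**Theorem 1.1 (Free energy expansion for arbitrary analytic singularities).** *Assume (A1)–(A3), and let $V$ be real-analytic near $\Sigma\neq\emptyset$. There are $q\in\mathbb N$ and constants $c_{\alpha,k}$ such that, for every $J>0$,*
$$\mathcal H_n=\sum_{\alpha\in\frac1q\mathbb Z,\ -J\le\alpha\le\theta}\ \sum_{k=0}^3c_{\alpha,k}\,n^\alpha(\log n)^k+O(n^{-J}).\tag{1.6}$$
*The leading term is as follows.*

- **(Power regime)** *If $\theta>0$, then $\mathcal H_n=(\mathcal C+o(1))n^\theta$, where*
$$\mathcal C=\frac1\pi\sum_{[j]}\int_0^\infty\tau\big(\xi^{2\kappa_j+\nu_j}P_j\big)\frac{d\xi}{\xi^{\kappa_j}}+\frac{\tau(x^m)}\pi\int_{\Sigma_m}c^{\frac1{m+2}}\,ds\;>\;0.\tag{1.7}$$
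*The sum is over the finitely many classes of non-real roots with $\theta_j=\theta$. In the last term, $m=1/\theta-2$, and $\Sigma_m$ is the union of the arcs along which $\Delta V\sim c\operatorname{dist}(\cdot,\Sigma)^m$ for a positive function $c$. That term is omitted if there are no such arcs.*

- **(Logarithmic regime)** *We have $\theta=0$ if and only if, at each $p\in\Sigma$, the lowest homogeneous part $b_p$ of $\Delta V$ is positive definite. Then $\Sigma$ is finite and $\mathcal H_n=\mathcal C\log n+O(1)$, where, with $\deg b_p=2d_p-2$,*
$$\mathcal C=\sum_{p\in\Sigma}\bigg(\frac{(d_p-1)^2}{12d_p}+\frac1{96\pi d_p}\int_0^{2\pi}\big(\partial_\alpha\log b_p(e^{i\alpha})\big)^2d\alpha\bigg).\tag{1.8}$$

**Remark 1 (The possible exponents).** Real roots have even multiplicity. Non-real roots come in conjugate pairs, so that $\nu_j\ge2\kappa_j$. Hence $\theta\le1/4$. The density $(x^2+y^2)^l(y^2+x^{2k})$ has
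$$\theta=\frac{k-1}{4k+2l}.$$
Thus every rational number in $[0,1/4)$ is produced by a single isolated zero, while a double zero along a curve gives $1/4$. For instance, $y^2+x^4$ contributes a term of order $n^{1/8}$, and $(y^2-x^3)^2+x^8$ one of order $n^{3/26}$.

All these densities occur under (A1)–(A3). Normalise the density on a disc, continue its logarithmic potential analytically from the inside across the circle, and extend it with sufficient growth.

**Remark 2 (Comparison with earlier predictions).** Formula (1.8) confirms the coefficient conjectured in [B] when $\Delta V\sim c|z-p|^{2d-2}$. If the definite form $b_p$ is not radial, the coefficient is strictly larger. If $b_p$ is only semidefinite, the anomaly is a power of $n$. For a radial density with a double zero on a circle, (1.7) is the constant found in [AL]. For zeros of higher order on a circle, it is the leading constant conjectured there.

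Theorem 1.1 rests on a local formula which does not require analyticity. For a smooth function $B\ge0$, let $p_t^+(z)$ be the diagonal of the heat kernel, with respect to $dA$, of
$$H_+=-\tfrac14(\nabla-i\mathbf A)^2+\tfrac12B,\qquad\operatorname{curl}\mathbf A=2B.$$
For constant $B$ it equals $B/(e^{tB}-1)$, read as $1/t$ when $B=0$. We measure the deviation from the constant field by
$$\mathsf e(B)=\int_0^\infty\Big(\frac{B(0)}{e^{tB(0)}-1}-p_t^+(0)\Big)\frac{dt}t.\tag{1.9}$$

Suppose that all zeros of $\Delta V$ in $S$ have order at most $r$, where $r\ge2$. Fix a smooth function $b$ on $\mathbb C$ which equals $\Delta V$ on $S$, is positive off $\Sigma$, and is constant near infinity. Let $\|f\|$ be the Euclidean norm of the Taylor coefficients of $f$ at $0$ of degree at most $r$. Put $M(z,t)=\|b(z+t\,\cdot)\|$, and define $\rho=\rho_n(z)$ and $\ell=\ell(z)$ by
$$n\rho^2M(z,\rho)=1,\qquad\ell=\max\{t\in[0,1]:M(z,t)\le2b(z)\}.$$
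Thus $\rho$ is the microscopic scale of the gas, as in [C, AS], and $\ell$ is the scale on which the density varies.

**Theorem 1.2 (Local formula and size of the anomaly).** *Assume (A1)–(A3), and that all zeros of $\Delta V$ in $S$ have finite order. Put $\mathsf e_n(z)=\mathsf e(nb(z+\cdot))$.*

*(i) There are constants $c_j$ such that, in the sense of asymptotic series,*
$$\mathcal H_n-\int_{\mathbb C}\mathsf e_n\,dA\sim-\frac1{48}\int_{\mathbb C\setminus S}|\nabla\log b|^2dA+\sum_{j\ge1}c_jn^{-j}.$$

*(ii) If $\Sigma\neq\emptyset$, there are $c,C>0$ such that, for all large $n$,*
$$c\,\mathcal N_n\le\mathcal H_n\le C\,\mathcal N_n,\qquad\text{where}\quad\mathcal N_n:=\int_S\frac{dA}{(\rho_n+\ell)^2}\ge c\log n .$$
*In particular, $\mathcal H_n\to+\infty$.*

**Remark 3 (Scope).** Assumption (A2) and the result (1.2) serve only to evaluate the free energy of a regular reference potential. The comparison with that potential, (2.7) below, also holds for disconnected droplets and singular boundaries. In this sense the conformal singularity term decouples from the multi-component term of [B]. We do not treat zeros of $\Delta V$ on $\partial S$, or diverging densities.

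**Remark 4 (Analytic torsion).** The integral of $\mathsf e_n$ is a renormalised analytic torsion. The link between torsion and determinantal partition functions on closed surfaces is due to [Q, KMMW]. In the physics literature, the term subtracted in (1.9) is the locally constant Euler–Heisenberg approximation [D]. For semipositive line bundles, Marinescu and Savale [MS] obtained the leading asymptotics of the torsion. The terms studied here are of lower order.

### Strategy of the proofs

Writing (1.9) as an average over Brownian loops shows that $\mathsf e$ is local and, apart from an explicit term, smooth in the field, even where the field vanishes (Lemma 2.2). We then deform $V$ to a regular potential. Quillen's anomaly identity and Hörmander estimates give Theorem 1.2(i).

The density $\mathsf e$ changes sign, so lower bounds need further ideas. A double counting argument shows that the line tension $\tau(P)$ is strictly positive (Lemma 2.5). A mass transport argument, in the spirit of [BS], then reduces Theorem 1.2(ii) to nearly constant fields and fields of one variable.

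Finally, resolution of singularities in the three variables $(z,\rho)$, used as in [At], yields the complete expansion. The Puiseux roots identify its leading term.

## 2. Proofs of main results

Throughout, $f\asymp g$ means that $f/g$ is bounded above and below by positive constants. The functional $\mathsf e$ is rotation invariant, and
$$\mathsf e(\delta_tB)=t^2\mathsf e(B),\qquad\delta_tB:=t^2B(t\,\cdot).\tag{2.1}$$
Call a family of smooth functions $B\ge0$ *tame* if, with uniform constants,
$$|\partial^\alpha B(\zeta)|\le C_\alpha(1+|\zeta|)^{C_\alpha},\qquad\big|\{|\zeta|\le L:B(\zeta)<\delta\}\big|\le CL^2\delta^{1/r}$$
for all $\alpha$, $L\ge1$ and $\delta>0$. By Fatou's lemma, the $C^\infty_{\rm loc}$ closure of a tame family is tame.

**Lemma 2.1.** *The functions $b_{z,t}=b(z+t\,\cdot)/M(z,t)$, for $z\in\mathbb C$ and $0<t\le1$, form a tame family. So do the nonnegative polynomials of degree at most $r$ and norm one. Moreover, $b_{z,t}$ differs from its Taylor polynomial of degree $r$ by $O(t)$ in $C^\infty_{\rm loc}$.*

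*Proof.* We have $M(z,t)\ge ct^r$. Taylor's formula therefore gives the derivative bounds and the last assertion.

Every limit of the functions $b_{z,t}$ has a nonzero $r$-jet at every point. By compactness, $\max_{|\alpha|\le r}|\partial^\alpha b_{z,t}|\ge c$ on the unit disc. Hence on each disc of a small fixed radius, either $b_{z,t}$ or one of its directional derivatives of order $j\le r$ is bounded away from zero. On an interval, $|f^{(j)}|\ge c$ implies $|\{|f|<\delta\}|\le C\delta^{1/j}$. This proves the sublevel bound for $L=1$.

For $Lt\le1$, apply this bound at scale $Lt$ and use $M(z,Lt)\ge M(z,t)$. For $Lt>1$, cover $D(z,Lt)$ by unit discs and apply it at scale one. The same argument works for polynomials, with no restriction on the scale. ∎

**Lemma 2.2.** *Put $F(B)=\mathsf e(B)-\frac12B(0)\log B(0)$. The following statements hold uniformly on a tame family.*

*(a) $F$ is bounded, and continuous for $C^\infty_{\rm loc}$ convergence. If two members agree on $D(0,L)$, their values differ by $O(L^{-J})$ for every $J$.*

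*(b) Suppose that $B_u(\zeta)$ is smooth in $(u,\zeta)$, for $u$ in a closed box, and that all mixed derivatives are polynomially bounded in $\zeta$. Then $F(B_u)$ is smooth in $u$, with derivatives controlled by these bounds.*

*(c) If $P(0)=1$ and $|h|\le2$, then $h^{-2}\mathsf e(P(h\,\cdot))$ has an expansion to all orders in $h^2$. Its first term is $(\gamma_1|\nabla\log P|^2+\gamma_2\nabla^2\log P)(0)$, where $\gamma_1,\gamma_2$ are universal constants.*

*Proof.* Let $\omega$ be the standard complex Brownian bridge from $0$ to $0$ on $[0,1]$. Define
$$X[B]=\frac12\int_0^1B(\omega_s)\,ds-i\int_0^1\mathbf A(\omega_s)\circ d\omega_s,\qquad\mathbf A(x,y)=(-y,x)\int_0^12sB(sx,sy)\,ds .$$
The Feynman–Kac–Itô formula [S] reads
$$p_t^+(0)=t^{-1}\,\mathbb E\,e^{-tX_t},\qquad X_t=X[B(\sqrt t\,\cdot)].\tag{2.2}$$
The variable $X[B]$ is linear in $B$, and its moments are controlled by polynomially weighted $C^1$ norms of $B$. Also $\operatorname{Re}X_t\ge0$. Rescaling $t$ in the constant field term of (1.9) gives
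$$F(B)=\gamma_0B(0)-\int_0^\infty\Big(p^+_t(0)-\frac1t+\frac{B(0)}2\mathbf 1_{t<1}\Big)\frac{dt}t\tag{2.3}$$
with a universal constant $\gamma_0$.

For $t\le1$, we have $|e^{-tX_t}-1+tX_t|\le t^2|X_t|^2$. Since the Lévy area has mean zero, $\mathbb EX_t=B(0)/2+O(\sqrt t)$. The bracket in (2.3) is thus $O(\sqrt t)$. In the setting of (b), so are its $u$-derivatives.

For $t\ge1$, we claim that
$$\mathbb E\,e^{-t\operatorname{Re}X_t}=O(t^{-J})\quad\text{for every }J.\tag{2.4}$$
Put $L=t^{1/(8r)}$ and $E=\{|\zeta|\le L:B(\sqrt t\zeta)<t^{-1/2}\}$, so that $|E|\le Ct^{-1/(4r)}$. By the Cauchy–Schwarz inequality, a Brownian motion started anywhere spends an expected time at most $C|E|^{1/2}$ in $E$ during $[0,1/2]$. By the Markov property, the $k$-th moment of this time is at most $k!\,(C|E|^{1/2})^k$. On $[0,1/2]$ the bridge has density at most $2$ with respect to Brownian motion. So, outside an event of probability $O(t^{-J})$, the bridge stays in $D(0,L)$ and spends time at least $1/4$ outside $E$. Then $t\operatorname{Re}X_t\ge\sqrt t/8$, which proves (2.4).

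The moments of the $u$-derivatives of $X_t$ grow polynomially in $t$. Boundedness, continuity and (b) now follow from (2.3) and (2.4) by dominated convergence. If two fields agree on $D(0,L)$, their variables $X_t$ agree unless $\sqrt t\,\omega$ leaves that disc. Their heat kernels therefore differ by $O(t^{-1}e^{-cL^2/t}(1+t)^{-J})$. This completes (a).

For (c), the functions $P(h\,\cdot)$ form a tame family, because $P\ge1/2$ on a fixed disc. By (b) and rotation invariance, $\mathsf e(P(h\,\cdot))$ is smooth and even in $h$, and it vanishes at $h=0$. Differentiating (2.2) shows that its second derivative at $0$ is a quadratic form in $\nabla P(0)$ plus a linear form in the Hessian of $P$ at $0$. Rotation invariance gives the stated expression. ∎

Write $B_z=b_{z,\rho}=n\rho^2b(z+\rho\,\cdot)$. Then $\mathsf e_n(z)=\rho^{-2}\mathsf e(B_z)$ and $\rho\le Cn^{-1/(r+2)}$. Where $\rho\le\ell$, apply (c) to $P=b(z+\ell\,\cdot)/b(z)$ and $h=(nb(z)\ell^2)^{-1/2}\in[\rho/\ell,\sqrt2\rho/\ell]$. Where $\rho>\ell$, apply (a). We obtain
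$$
\begin{aligned}
\mathsf e_n&=\gamma_1|\nabla\log b|^2+\gamma_2\nabla^2\log b+O(\rho^2\ell^{-4})&&\text{where }\rho\le\ell,\\
|\mathsf e_n|&\le C(\rho+\ell)^{-2}&&\text{everywhere}.
\end{aligned}\tag{2.5}
$$
On compact sets disjoint from $\Sigma$, part (c) gives a uniform expansion of $\mathsf e_n$ in powers of $1/n$. Near infinity, part (a) gives $\mathsf e_n(z)=O((n|z|^2)^{-J})$. We shall see below that $\gamma_1=1/48$.

We next relate $\mathsf e$ to Bergman densities. For a weight $\Phi$ and an open set $\Omega$, let
$$K_\Phi^\Omega(z)=\sup\Big\{|f(z)|^2e^{-\Phi(z)}:f\in\mathcal O(\Omega),\ \int_\Omega|f|^2e^{-\Phi}dA\le1\Big\},\qquad K_\Phi=K^{\mathbb C}_\Phi .$$
The following is a planar form of the anomaly formula of [Q].

**Lemma 2.3.** *Let $W_s=W+s\psi$ be smooth and put $B_s=\Delta W_s$. Suppose that $B_0,B_1\ge0$ have only zeros of finite order, and that one of the following holds.*

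*(I) $B_0$ is constant near infinity and $\psi$ has compact support.*

*(II) $W$ and $\psi$ depend only on $x$, and $B_0$ and $\psi$ have a common period.*

*Then, with integrals over $\mathbb C$ in case (I) and over one period in case (II),*
$$\int\big[F(B_1(z+\cdot))-F(B_0(z+\cdot))\big]=-\int_0^1\!\!\int\psi\,(K_{W_s}-B_s)\,ds.\tag{2.6}$$

*Proof.* Let $a=\bar\partial+\frac12\bar\partial W_s$ on $L^2(dA)$. Then $H_+=aa^*$ and $H_-:=a^*a=H_+-B_s$. Let $p_t^-$ be the heat kernel diagonal of $H_-$.

Write $\operatorname{Tr}$ for the integral of a kernel along the diagonal, over $\mathbb C$ or over a period cell. Since $B_s$ is bounded with all its derivatives, the heat kernels and their covariant derivatives have Gaussian off-diagonal bounds. Fubini's theorem therefore justifies the cyclic permutations below. In case (I) each product contains a compactly supported factor, and in case (II) all factors commute with the magnetic lattice translations.

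From $\partial_sa=\frac12[a,\psi]$ we get $\partial_sH_+=a\psi a^*-\frac12(\psi H_++H_+\psi)$. Duhamel's formula and the identity $a^*e^{-tH_+}a=H_-e^{-tH_-}$ give
$$\int\partial_sp_t^+=-t\operatorname{Tr}\psi\big(H_-e^{-tH_-}-H_+e^{-tH_+}\big)=t\,\partial_t\int\psi\,(p_t^--p_t^+).$$
As $t\to0$, we have $p_t^--p_t^+\to B_s$, by (2.2) and its analogue for $H_-$. As $t\to\infty$, $p_t^+$ decreases to $0$, and $p_t^-$ decreases to the diagonal of the projection onto $\ker a$, which is $K_{W_s}$. Integrate against $-ds\,dt/t$, and use (2.3) together with $\int(B_1-B_0)=0$. ∎

The next lemma is a weighted estimate of the kind used in [C, De].

**Lemma 2.4.** *Let $\Phi\in C^{1,1}_{\rm loc}(\mathbb C)$ be subharmonic, and smooth with $\Delta\Phi\le Cn$ on a bounded open set $\Omega$. Let $\eta_1,\eta_2\in C_c^\infty(\Omega;[0,1])$ satisfy $\eta_1=1$ on $D(z,n^{-1/2})$ and $\eta_2=1$ on $\operatorname{supp}\eta_1$. Suppose that $|\partial^\alpha\eta_i|\le Cn^{|\alpha|/4}$ for $|\alpha|\le2$, and that $\Delta\Phi\ge cn$ on $\operatorname{supp}\nabla\eta_i$. Then*
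$$0\le K_\Phi^\Omega(z)-K_\Phi(z)\le C'e^{-c'n^{1/4}}.$$

*Proof.* Normalise $\Phi(z)=0$, and write $\|\cdot\|_\Phi$ for the weighted $L^2$ norm. The submean inequality on $D(z,n^{-1/2})$ gives $|f(z)|^2\le Cn\|f\|_\Phi^2$ whenever $f$ is holomorphic on that disc.

Put $g=\epsilon n^{1/4}(1-\eta_1)$, with $\epsilon$ small. Let $k$ and $k'$ be the reproducing kernels at $z$ on $\Omega$ for the weights $\Phi$ and $\Phi+2g$. In the second weight, $k'-e^{2g}k$ is orthogonal to all holomorphic functions. For large $n$ we have $16|\bar\partial g|^2\le\Delta(\Phi+2g)$, so Hörmander's estimate gives
$$\|k'-e^{2g}k\|_{\Phi+2g}\le\tfrac12\|e^{2g}k\|_{\Phi+2g}.$$
Consequently $\|e^gk\|_\Phi\le2\|k'\|_{\Phi+2g}\le C\sqrt n$.

We have $g=\epsilon n^{1/4}$ wherever $\nabla\eta_2\ne0$. Hörmander's theorem on $\mathbb C$ thus provides $u$ with $\bar\partial u=k\bar\partial\eta_2$ and $\|u\|_\Phi\le Ce^{-cn^{1/4}}$. Testing $K_\Phi(z)$ with the entire function $\eta_2k-u$ gives
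$$k(z)\le K_\Phi(z)^{1/2}\big(k(z)^{1/2}+\|u\|_\Phi\big)+C\sqrt n\,\|u\|_\Phi .$$
Since $K_\Phi(z)\le k(z)=K_\Phi^\Omega(z)\le Cn$, the lemma follows. ∎

**Proof of Theorem 1.2(i).** Choose $\psi\in C_c^\infty(\operatorname{int}S)$ with $b_1:=b+\Delta\psi>0$. A small multiple of $|z|^2$, cut off outside a neighbourhood of $\Sigma$, will do. For $0\le s\le1$, the potential $V_s=V+s\psi$ has droplet $S$ and density $b_s=b+s\Delta\psi$, and $\check V_s=\check V+s\psi$. If $R_{n,s}$ is its one-point function, then
$$\partial_s\log Z_n(V_s)=-n\int\psi R_{n,s}\,dA,\qquad\partial_sI_{V_s}=\int\psi\, b_s\,dA.$$

Take an open set $\Omega\Subset\operatorname{int}S$ containing $\operatorname{supp}\psi$, and a cutoff $\eta\in C_c^\infty(\operatorname{int}S)$ equal to one near $\overline\Omega$. With $\check V^\flat$ a mollification of $\check V$, put
$$V^\sharp=\eta\check V+(1-\eta)(\check V^\flat+\epsilon|z|^2).$$
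For small $\epsilon$ and a fine enough mollification, $\Delta V^\sharp$ is smooth, positive off $\Sigma$, and constant near infinity. Also $V^\sharp=V$ on $\Omega$.

Entire functions in $L^2(e^{-n\check V_s})$ are polynomials of degree less than $n$. Since $\check V_s\le V_s$, it follows that
$$K_{n\check V_s}\le R_{n,s}\le K^\Omega_{nV_s}\quad\text{on }\Omega.$$
Apply Lemma 2.4 to $n\check V_s$ and to $W_s=n(V^\sharp+s\psi)$. We obtain $R_{n,s}=K_{W_s}+O(e^{-cn^{1/4}})$ on $\operatorname{supp}\psi$, uniformly in $s$.

Now use Lemma 2.3(I). By the locality in Lemma 2.2(a), we may replace $\Delta V^\sharp$ by $b$ on the left side of (2.6), at a cost $O(n^{-J})$. Writing $\mathsf e_n^1(z)=\mathsf e(nb_1(z+\cdot))$, we arrive at
$$
\begin{aligned}
\log\frac{Z_n(V)}{Z_n(V_1)}={}&-n^2(I_V-I_{V_1})-\frac n2\int_S(b\log b-b_1\log b_1)\,dA\\
&+\int_{\mathbb C}(\mathsf e_n-\mathsf e_n^1)\,dA+O(n^{-J})
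\end{aligned}\tag{2.7}
$$
for every $J$. That is, $\mathcal H_n[V]-\mathcal H_n[V_1]=\int(\mathsf e_n-\mathsf e_n^1)\,dA+O(n^{-J})$.

In Appendix A we check that (1.2) remains valid for the smooth potential $V_1$. By (2.5) and the remarks after it, $\int\mathsf e_n^1dA$ has an expansion in powers of $1/n$ beginning with $\gamma_1\int_{\mathbb C}|\nabla\log b_1|^2dA$. Taking $V=|z|^2$, $b=1$ and any small $\psi\ne0$ shows that $\gamma_1=1/48$. The assertion for general $V$ follows. ∎

We turn to fields of one variable.

**Lemma 2.5.** *Let $P\ge0$ be a nonconstant polynomial in $x=\operatorname{Re}z$. Then*
$$\int_{\mathbb R}\mathsf e(P(x+\cdot))\,dx=\tau(P)>0.$$

*Proof.* **Step 1: the identity for periodic fields.** Let $B(x)\ge0$ be smooth and periodic, with zeros of finite order, and let $W''=4B$. Define $\tau_{\rm per}(B)$ as in (1.5), with the outer integral taken over one period. We claim that
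$$\int_{\rm period}\mathsf e(B(x+\cdot))\,dx=\tau_{\rm per}(B).\tag{2.8}$$

Let $\Lambda(k)=\log\int e^{kx-W(x)}dx$, let $W^*$ be the Legendre transform of $W$, and let $\Pi$ be the integral of $W''$ over a period. The function $\Lambda-W^*$ is $\Pi$-periodic. The substitution $k=W'(x)$ gives
$$\tau_{\rm per}(B)=\frac14\int_0^\Pi(\Lambda-W^*)\,dk+\frac12\int_{\rm period}B\log\frac{2B}\pi\,dx.$$
Fourier transformation in $y$ gives $K_W(x)=\frac14\int_{\mathbb R} e^{kx-W(x)-\Lambda(k)}dk$. Hence the derivative of the first term along $W+s\psi$, with $\psi$ periodic, is $-\int_{\rm period}\psi(K_W-B)\,dx$.

By Lemma 2.3(II), the two sides of (2.8) change by the same amount when $B$ is deformed linearly to its mean. Both vanish for a constant field. This proves (2.8).

**Step 2: positivity for periodic fields.** For $k=W'(x)$, put $q(k)=1/W''(x)$. Split the inner integral in (1.5) at $u=x$ as $I_+(k)+I_-(k)$. By the inequality of arithmetic and geometric means,
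$$\tau_{\rm per}(B)=\frac14\int_0^\Pi\log\frac{I_++I_-}{\sqrt{2\pi q}}\,dk\ge\frac18\sum_\pm\int_0^\Pi\log\frac{I_\pm}{\sqrt{\pi q/2}}\,dk.\tag{2.9}$$
For $v>0$, define $\lambda=\lambda_v(k)>0$ by
$$\int_k^{k+\lambda}(j-k)\,q(j)\,dj=v.\tag{2.10}$$
The left side equals $W(u)-W(x)-k(u-x)$, where $W'(u)=k+\lambda$. Therefore $I_+(k)=\int_0^\infty e^{-v}\lambda_v(k)^{-1}dv$. Jensen's inequality for the probability measure $d\varpi=e^{-v}dv/\sqrt{\pi v}$ gives
$$\log\frac{I_+}{\sqrt{\pi q/2}}=\log\int\Big(\frac{q\lambda_v^2}{2v}\Big)^{-1/2}d\varpi\ge-\frac12\int\log\frac{q\lambda_v^2}{2v}\,d\varpi .\tag{2.11}$$
Here $\log q$ is integrable over a period and $|\log\lambda_v|\le C(1+|\log v|)$, so we may integrate in $k$ first.

Fix $v$. The map $T(k)=k+\lambda(k)$ is an increasing homeomorphism which commutes with translation by $\Pi$. Put $\lambda^*(j)=j-T^{-1}(j)$. Integrating (2.10) over a period and exchanging the integrals, we find
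$$\int_0^\Pi\frac{q(j)\lambda^*(j)^2}{2v}\,dj=\Pi .$$
Moreover, $\lambda$ is continuous, periodic and of bounded variation. Hence
$$\int_0^\Pi\log\lambda^*\,dj=\int_0^\Pi\log\lambda\,(dk+d\lambda)=\int_0^\Pi\log\lambda\,dk.$$
With $G(y)=y-1-\log y\ge0$, these two identities give
$$-\int_0^\Pi\log\frac{q\lambda^2}{2v}\,dk=\int_0^\Pi G\Big(\frac{q(\lambda^*)^2}{2v}\Big)dj.$$
The term $I_-$ is treated in the same way, by reflection. From (2.9) and (2.11) we conclude that
$$\tau_{\rm per}(B)\ge\frac1{16}\int\!\!\int_0^\Pi G\Big(\frac{q(\lambda_v^*)^2}{2v}\Big)dj\,d\varpi(v).\tag{2.12}$$

**Step 3: polynomials.** Let $d=\deg P$. Take a cutoff $\eta$ equal to one on $[-1,1]$ and supported in $(-2,2)$. Let $B_L$ be the $6L$-periodic function equal to $\eta(x/L)P(x)+(1-\eta(x/L))L^d$ on $[-3L,3L]$.

For large $L$, the $B_L$ form a tame family (with $r=d$) converging to $P$. For a large fixed $R$ and $R\le|x|\le3L$, we have $B_L(x)\asymp|x|^d$, and the functions $B_L(x+|x|\,\cdot)/B_L(x)$ are also tame. In this range both integrands in (2.8) are $O(x^{-2})$, uniformly in $L$. For the left side this is Lemma 2.2(c). For the right side it is Laplace's method for a convex phase, whose relative error is $O(1/(x^2B_L(x)))$. Dominated convergence proves the identity in the lemma.

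Finally, normalise $W'(0)=0$ and choose $x_0$ with $P(x_0)P'(x_0)\neq0$. Near $W'(x_0)$ the function $q$ is strictly monotone and independent of $L$. For $j$ near this point and $v$ small, (2.10) shows that $q(j)\lambda_v^*(j)^2\ne2v$. Hence the right side of (2.12) is bounded below by a positive constant independent of $L$. ∎

**Proof of Theorem 1.2(ii).** Let $p\in\Sigma$. Since $b(p)=0$, Lemma 2.1 at scale $|z-p|$ gives $\ell(z)\le C|z-p|$. Together with $\rho\le Cn^{-1/(r+2)}$, this shows that $\mathcal N_n\ge c\log n$. The upper bound for $\mathcal H_n$ follows from (2.5) and part (i). It remains to show that $\mathcal N_n^{-1}\int\mathsf e_n\,dA$ has a positive lower limit. We work along a subsequence realising that limit.

**Step 1: a limiting measure.** Let $P_z$ be the Taylor polynomial of $B_z$ of degree $r$. It has norm one. Put $\varepsilon(z)=\|P_z-P_z(0)\|$. The definitions of $\rho$ and $\ell$ give
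$$\rho\le\ell\ \Rightarrow\ \varepsilon\le2\rho/\ell,\qquad\qquad\varepsilon\le\tfrac12\ \Rightarrow\ \rho/\ell\le\max(\rho,\varepsilon^{1/r}).\tag{2.13}$$

Fix a smooth function $\vartheta$ on the unit sphere of polynomials, equal to one near the constant $1$ and supported close to it. Set
$$\tilde{\mathsf e}_n=\mathsf e_n-\gamma_2\operatorname{div}\big(\vartheta(P_z)\nabla\log b\big).$$
This has the same integral as $\mathsf e_n$. We have $\tilde{\mathsf e}_n(z)=\rho^{-2}\tilde{\mathsf e}(B_z)$, where $\tilde{\mathsf e}(B)$ is the value at $0$ of the same expression with $B$ in place of $nb$. The functional $\tilde{\mathsf e}$ satisfies (2.1), and it is continuous on the closure of the families in Lemma 2.1.

Let $\mathcal P$ be the space of nonconstant real polynomials of degree at most $r$, and let $\mathcal P_1$ be its subset of norm one. For $P\in\mathcal P$, define $\rho(P)$ and $\ell(P)$ by $\|\delta_\rho P\|=1$ and $\|P(\ell\,\cdot)\|=2|P(0)|$, and put $g(P)=(\rho(P)+\ell(P))^{-2}$. The function $g$ is continuous and satisfies (2.1). The proof of (2.5) gives $|\tilde{\mathsf e}(P)|\le Cg(P)$ for $P\ge0$.

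Let $\mu_n$ be the image of $\mathcal N_n^{-1}\rho^{-2}\mathbf 1_S\,dA$ under $z\mapsto P_z$, restricted to $\mathcal P_1$. By (2.13) these measures are locally bounded, so we may assume that $\mu_n\to\mu$ vaguely. Then $\int g\,d\mu\le1$. By Lemma 2.1, $\mu$ is carried by nonnegative polynomials.

Let $f_\delta$ be a continuous function of $\varepsilon$ with $\mathbf 1_{\varepsilon\ge2\delta}\le f_\delta\le\mathbf 1_{\varepsilon\ge\delta}$. Apply Lemma 2.1 and continuity to $f_\delta\tilde{\mathsf e}_n$, and apply (2.5) and (2.13) to $(1-f_\delta)\tilde{\mathsf e}_n$. For each small $\delta$, this gives
$$\frac1{\mathcal N_n}\int\mathsf e_n\,dA\ge\int f_\delta\tilde{\mathsf e}\,d\mu+\frac1{48\mathcal N_n}\int_{S\cap\{\varepsilon<\delta\}}|\nabla\log b|^2dA-C\delta^{2/r}-o(1).\tag{2.14}$$

**Step 2: the case $\mu=0$.** Suppose that $0<\ell(z)\le\ell_0$, with $\ell_0$ small. Then $b(z+\ell\,\cdot)/b(z)$ is close to a polynomial with value $1$ at the origin and norm $2$. By compactness there is $a>0$ such that on $D_z=D(z,a\ell(z))\subset S$ we have $b\asymp b(z)$ and $\ell\asymp\ell(z)$, and such that
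$$\int_{D_z}|\nabla\log b|^2dA\ge c .$$
If also $\rho(z)\le\delta'\ell(z)$, with $\delta'$ small in terms of $\delta$, then $\varepsilon<\delta$ on $D_z$. Integrating in $z$ against $\ell^{-2}dA$ and using Fubini's theorem, we obtain
$$\int_{S\cap\{\varepsilon<\delta\}}|\nabla\log b|^2dA\ge c\int_{\{\rho\le\delta'\ell,\ \ell\le\ell_0\}}\ell^{-2}dA,$$
with $c$ independent of $\delta$. The set $\{\ell>\ell_0\}$ contributes $O(1)$ to $\mathcal N_n$. By (2.13) and $\mu=0$, the set $\{\rho>\delta'\ell\}$ contributes $o(\mathcal N_n)$. So (2.14), with $\delta$ small, gives a positive lower limit.

**Step 3: the case $\mu\ne0$.** By (2.14), it suffices to prove that $\int\tilde{\mathsf e}\,d\mu>0$.

Let $\mathfrak m$ be the image of $d\mu\,dt/t^3$ under $(P,t)\mapsto\delta_tP$. It is the vague limit on $\mathcal P$ of the images of $\mathcal N_n^{-1}dA(z)\,dt/t^3$ under the map sending $(z,t)$ to the Taylor polynomial of $nt^2b(z+t\,\cdot)$. On the preimage of a compact subset of $\mathcal P$, we have $t\asymp\rho\to0$ and $z$ tends to $\Sigma$. The substitution $z\mapsto z+tw$ preserves $dA\,dt/t^3$. By Lemma 2.1, it translates the polynomial by $w$, up to an error $O(t)$. Hence $\mathfrak m$ is invariant under all translations $P\mapsto P(\cdot+w)$.

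Let $P_{\rm top}$ be the top homogeneous part of $P$. Choose $\eta\ge0$ with $\int_0^\infty\eta\,dt/t=1$, and put
$$d\tilde{\mathfrak m}=\eta\big(\|P_{\rm top}\|^{1/(\deg P+2)}\big)\,d\mathfrak m .$$
This measure is again translation invariant. Moreover, $\int f\,d\tilde{\mathfrak m}=\int f\,d\mu$ for every $\mu$-integrable $f$ satisfying (2.1).

Suppose that $P$ is not a function of a single linear form. We claim that $|w|\le C_P(1+\|P(\cdot+w)\|)^r$. Let $d=\deg P$, and denote homogeneous parts by $P_{(j)}$. The part of $P(\cdot+w)$ of degree $d-1$ is $P_{(d-1)}+w\cdot\nabla P_{(d)}$. It controls $w$ unless, after a rotation, $P_{(d)}=cx^d$. In that case it controls $\operatorname{Re}w$. If $j$ is then maximal with $\partial_yP_{(j)}\neq0$, the part of degree $j-1$ is $(\operatorname{Im}w)\,\partial_yP_{(j)}$ plus a polynomial in $\operatorname{Re}w$. This proves the claim.

On the invariant set $\mathcal P'$ of such polynomials we may therefore define
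$$\Psi(P)=e^{-\|P\|}\Big/\int e^{-\|P(\cdot+w)\|}dA(w)>0.$$
Its integral along each orbit is one. By translation invariance,
$$1\ge\int_{\mathcal P'}g\,d\tilde{\mathfrak m}=\int_{\mathcal P'}\Psi(P)\int_{\mathbb C}g(P(\cdot+w))\,dA(w)\,d\tilde{\mathfrak m}(P).$$
The top coefficients show that $\rho(P(\cdot+w))\le C_P$ and $\ell(P(\cdot+w))\le C_P(1+|w|)$. So the inner integral is infinite, and $\tilde{\mathfrak m}(\mathcal P')=0$.

Thus $\tilde{\mathfrak m}$ is carried by polynomials in one linear form. On the invariant set where $\partial_xP\not\equiv0$, repeat the construction with horizontal translations only, obtaining a weight $\Psi_1>0$. The integral of $\tilde{\mathsf e}$ over this set equals
$$\int\Psi_1(P)\int_{\mathbb R}\tilde{\mathsf e}(P(\cdot+x))\,dx\,d\tilde{\mathfrak m}(P).$$
The divergence term contributes nothing to the inner integral, which is therefore strictly positive by Lemma 2.5. On the remaining set we use vertical translations. Hence $\int\tilde{\mathsf e}\,d\mu=\int\tilde{\mathsf e}\,d\tilde{\mathfrak m}>0$. ∎

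From now on $b$ is real-analytic near $\Sigma$. Since $\Sigma$ is compact, its zeros then have finite order.

**Lemma 2.6.** *The integral $\int\mathsf e_n\,dA$ has a complete asymptotic expansion in the functions $n^\alpha(\log n)^k$, with $0\le k\le3$ and with $\alpha\in\frac1q\mathbb Z$ bounded above, for some $q\in\mathbb N$.*

*Proof.* Away from $\Sigma$ we already have an expansion in powers of $1/n$. Let $\eta$ be a cutoff supported in a small disc where $b$ is analytic. We have
$$\mathsf e_n=\rho^{-2}F(b_{z,\rho})+nb\log\rho+\tfrac12nb\log(nb).$$
It therefore suffices to expand $\mathcal A=\int Q(z,\rho_n(z))\,dA(z)$ for
$$Q(z,t)=\eta(z)\,t^{-2}F(b_{z,t})\qquad\text{and}\qquad Q(z,t)=\eta(z)\,b(z)\log t .$$
We may multiply $Q$ by a cutoff in $t$ which equals one near $0$.

The function $E(z,t)=t^4M(z,t)^2$ is analytic and vanishes exactly on $\{t=0\}$. The scale $\rho_n(z)$ is the positive solution of $E=\epsilon$, where $\epsilon=n^{-2}$. For $\operatorname{Re}s$ large, it follows that
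$$\int_0^\infty\mathcal A(\epsilon)\,\epsilon^s\,d\epsilon=\iint_{t>0}Q\,E^s\,\partial_tE\;dA\,dt.\tag{2.15}$$

We use Hironaka's theorem in the form stated in [At]. There is a proper analytic map from a real-analytic manifold, which is an isomorphism over $\{E\ne0\}$, such that the pullback of $E$ is locally a unit times a monomial $u^{\mathbf a}$, with $u\in\mathbb R^3$. The factors $t$ and $M^2$ of $E$ are then also units times monomials. Since $M^2\ge0$, its monomial is a square $u^{2\mathbf b}$.

The analytic functions $t^r$ and $t^{|\alpha|}\partial^\alpha b(z)$, for $|\alpha|\le r$, are $O(M)$. Their pullbacks are therefore divisible by $u^{\mathbf b}$. By Taylor's formula,
$$b_{z,t}(\zeta)=\sum_{|\alpha|\le r}\frac{t^{|\alpha|}\partial^\alpha b(z)}{\alpha!\,M}\zeta^\alpha+\frac{t^{r+1}}M\,\mathcal R(z,t,\zeta),$$
where $\mathcal R$ is smooth and its derivatives are polynomially bounded in $\zeta$. Thus $b_{z,t}(\zeta)$ extends smoothly to the closure of each orthant lying over $\{t>0\}$. By Lemmas 2.1 and 2.2(b), so does $F(b_{z,t})$. The Jacobian of the map has constant sign on each open orthant, so its modulus is smooth there as well.

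Use a partition of unity, and absorb the unit of $E$ into a coordinate with $a_i>0$. Then (2.15) becomes a finite sum of integrals
$$\int_{\mathbb R_+^3}u^{s\mathbf a+\mathbf c}(\log u_i)^{k}f(u)\,du,\qquad k\in\{0,1\},\quad f\in C_c^\infty(\mathbb R^3),$$
where $\mathbf c\in\mathbb Z^3$ and $c_l\ge0$ whenever $a_l=0$. Repeated integration by parts continues each of them meromorphically, with rapid decay in vertical strips. The poles have order at most four and lie in the sets $a_l^{-1}\mathbb Z$ with $a_l>0$. Mellin inversion and a shift of the contour give the expansion. ∎

It remains to identify the leading term. Fix a small rectangle centred at $p\in\Sigma$ on which (1.3) holds, with the roots well inside its vertical range. We work in the half $x>0$. Define $t_j=t_j(x)>0$ and $d_j$ by
$$nt_j^2\prod_i\big(t_j+|y_i-y_j|\big)=1,\qquad d_j=|y-y_j(x)|+t_j(x).$$

**Lemma 2.7.** *On the half-rectangle, $\rho+\ell\asymp\min_jd_j$. The integral of $d_j^{-2}$ over it is of order $n^{\theta_j}$ if $\theta_j>0$, and of order $\log n$ if $\theta_j=0$.*

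*Proof.* For small $t$,
$$M(z,t)\asymp\sup_{D(z,t)}b\asymp\prod_i\big(t+|y-y_i(x)|\big).\tag{2.16}$$
The first comparison follows from Lemma 2.1. In the second, the upper bound holds because Puiseux series of order at least one are Lipschitz. For the lower bound, choose $y'\in[y-t,y+t]$ at distance at least $ct$ from all the roots.

Dividing (2.16) by $b(z)$ shows that $\ell\asymp\min_i|y-y_i|$. Since $d_j+|y-y_i|\ge t_j+|y_i-y_j|$, (2.16) also gives $\rho\le Cd_j$ for every $j$. Conversely, let $y_j$ be a root nearest to $y$. Then $|y_i-y_j|\le2|y-y_i|$ and $|y-y_i|\le|y_i-y_j|+C\ell$. So (2.16) at $t=\rho+\ell$ gives $t_j\le C(\rho+\ell)$. This proves the first assertion.

Integration in $y$ gives $\int d_j^{-2}dy\asymp(|\operatorname{Im}y_j|+t_j)^{-1}$. Furthermore, $t_j$ is comparable to the solution of $nt^2\prod_i(t+x^{\kappa_{ij}})=1$, which is nonincreasing in $x$.

If $y_j$ is real, then $t_j\ge cn^{-\theta_j}$, and the two sides are comparable when $x$ is bounded below. This gives the claim for real roots.

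If $y_j$ is not real, put $x_*=n^{-1/(2\kappa_j+\nu_j)}$. Then $t_j(x_*)\asymp x_*^{\kappa_j}$, and monotonicity gives
$$|\operatorname{Im}y_j|+t_j\ge c\,(x^{\kappa_j}+x_*^{\kappa_j}),\tag{2.17}$$
with both sides comparable for $x\ge x_*$. The integral in $x$ is therefore of order $x_*^{1-\kappa_j}=n^{\theta_j}$ if $\kappa_j>1$, and of order $\log n$ if $\kappa_j=1$. ∎

**Proof of Theorem 1.1.** By Theorem 1.2(i) and Lemma 2.6, $\mathcal H_n$ has a complete expansion. Once its leading term is identified, (1.6) follows.

Cover $\Sigma$ by finitely many small rectangles as above, and take a subordinate partition of unity. Near a point of $\Sigma$ other than the centre of a rectangle containing it, $b$ is a unit times a power of the equation of a smooth curve. So non-real roots occur only at the finitely many centres. Lemma 2.7 shows that the maximum in (1.4) is attained at one of these centres. The region away from $\Sigma$ contributes $O(1)$ to $\int\mathsf e_n\,dA$.

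*Power regime.* On each half-rectangle put $w_j=d_j^{-2}/\sum_id_i^{-2}$. By (2.5) and Lemma 2.7, $|w_j\mathsf e_n|\le Cd_j^{-2}$. Roots with $\theta_j<\theta$ therefore contribute $o(n^\theta)$.

Let $y_j$ be a non-real root with $\theta_j=\theta$, and write $\kappa=\kappa_j$ and $\nu=\nu_j$. Suppose that $\kappa_{ij}\ge\kappa$, so that $\kappa_i\ge\kappa$. The function
$$k\mapsto\frac{k-1}{2k+\sum_l\min(k,\kappa_{il})}$$
is strictly increasing. It takes the value $\theta$ at $\kappa$, and the value $\theta_i$ at $\kappa_i$ (as a limit if $\kappa_i=\infty$). Hence $\kappa_i=\kappa$ and $\theta_i=\theta$. The classes $[j]=\{i:\kappa_{ij}\ge\kappa_j\}$ thus partition the non-real roots of maximal exponent.

Let $v=v(x)$ be arclength along the graph of $\operatorname{Re}y_j$, and substitute
$$v=x_*\xi,\qquad y=\operatorname{Re}y_j(x)+v^\kappa v'(x)\,\eta .$$
Then $v^{-2\kappa}dx\,dy=n^\theta\xi^{-\kappa}d\xi\,d\eta$. For fixed $(\xi,\eta)$ and $n\to\infty$, we have $\sum_{i\in[j]}w_i\to1$. By (1.3), we also have
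$$nv^{2\kappa}b(z+v^\kappa\zeta)\longrightarrow\xi^{2\kappa+\nu}P_j\big(\eta+\zeta\cdot N(0)\big),$$
and by Lemma 2.1 this convergence takes place in a tame family. By (2.17), the rescaled integrand is dominated by $C\xi^{-\kappa}(1+|\eta|+\xi^{-\kappa})^{-2}$, which is integrable because $\kappa>1$. Lemmas 2.2(a) and 2.5 now show that the class contributes
$$\Big(\frac1\pi\int_0^\infty\tau(\xi^{2\kappa+\nu}P_j)\,\xi^{-\kappa}d\xi+o(1)\Big)n^\theta .$$

For a real root of multiplicity $m=1/\theta-2$, substitute $y=y_j(x)+n^{-\theta}v'(x)\eta$. The weights of the $m$ coinciding roots have sum tending to one. The field rescaled by $n^{-\theta}$ converges to $c(v)(\eta+\zeta\cdot N(v))^m$, and the integrand is dominated by $C(1+|\eta|)^{-2}$. By scaling, $\tau(cx^m)=c^{1/(m+2)}\tau(x^m)$. This gives the last term of (1.7). The positivity of $\mathcal C$ follows from Lemma 2.5.

*Logarithmic regime.* We have $\theta=0$ exactly when all $\kappa_j$ equal one. This means that $b_p=u(0,0)\prod_j(y-y_j'(0)x)$ has no real linear factor, that is, $b_p$ is positive definite.

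Take $p=0$ and $d=d_p$, and put $r_n=Kn^{-1/(2d)}$ with $K$ large. Near $0$ we have $\ell\asymp|z|$. On $|z|\le r_n$ we have $\rho\asymp r_n$, so this disc contributes $O(1)$. Outside it, $\rho\le\ell$ and $\rho^2/\ell^2\asymp(n|z|^{2d})^{-1}$. The error term in (2.5) thus contributes $O(1)$. By Green's formula, so does the term $\gamma_2\nabla^2\log b$. Finally,
$$|\nabla\log b|^2=|z|^{-2}\Big((2d-2)^2+\big(\partial_\alpha\log b_p(e^{i\alpha})\big)^2\Big)+O(|z|^{-1}),\qquad\alpha=\arg z .$$
Integrating against $\frac1{48}dA$ over $r_n<|z|<c$ gives (1.8). ∎

## Appendix A. The regular expansion for potentials that are smooth in the bulk

We show that (1.2) holds under (A1)–(A3) whenever $\Sigma=\emptyset$, without analyticity in the interior of $S$.

Let $f$ solve $\Delta f=-1$ in $S$ with $f=0$ on $\partial S$. It is positive inside, continues analytically across $\partial S$, and vanishes there to first order. Fix a large integer $k$. Solving $k$ successive Dirichlet problems with analytic data, we can write
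$$V=\sum_{j<k}f^jh_j+f^kg$$
near $S$, with $h_j$ harmonic and $g$ smooth.

Choose a polynomial $\tilde g$ close to $g$ in $C^2(S)$. Put $\psi=\eta f^k(\tilde g-g)$, where the cutoff $\eta$ equals one near $S$ and is supported in a thin neighbourhood of $S$. Near $S$ we have $V-\check V\ge c\operatorname{dist}(\cdot,S)^2$. Hence the potentials $V_s=V+s\psi$, for $0\le s\le1$, all have droplet $S$, positive density $b_s$, and $\check V_s=\check V+s\psi\mathbf 1_S$. They satisfy (A1)–(A3) and have the same $\mathcal F_\partial$. The potential $V_1$ is analytic near $S$, so (1.2) applies to it.

The submean inequality and the maximum principle give the standard bound $R_{n,s}\le Cne^{-n(V_s-\check V_s)}$; see [AHM]. Points outside $S$, or within $n^{-1/4}$ of $\partial S$, therefore contribute $O(n^{2-k/4})$ to $n\int\psi R_{n,s}\,dA$.

At any other point $z$, apply Lemma 2.4 with $\Omega=D(z,n^{-1/4})$. It identifies $R_{n,s}(z)$, up to $O(e^{-cn^{1/4}})$, with the Bergman density of $\mathcal O(n)\otimes K_{\mathbb P^1}$ for a smooth positive metric on $\mathcal O(1)$ whose curvature density equals $b_s$ near $z$. Here we use that adding a harmonic function to the weight does not change $K^\Omega$ on a disc. The Bergman expansion is uniform in compact families of metrics [MM, Theorem 4.1.1], and its first three coefficients are known [W]. It gives
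$$R_{n,s}=nb_s+\frac12\Delta\log b_s+\frac1{6n}\Delta\Big(\frac{\Delta\log b_s}{b_s}\Big)+\sum_{j=2}^{J}\frac{a_j[b_s]}{n^{j}}+O(n^{-J-1}),$$
where the $a_j$ are local differential expressions.

Insert this into $\partial_s\log Z_n(V_s)=-n\int\psi R_{n,s}\,dA$ and integrate by parts over $S$. No boundary terms appear, because $\psi$ vanishes to order $k$ on $\partial S$. The first three terms become the $s$-derivative of
$$-n^2I_{V_s}-\frac n2\int_Sb_s\log b_s\,dA+\frac1{48}\int_S|\nabla\log b_s|^2dA .$$
The remaining terms are constant multiples of $n^{-1},n^{-2},\dots$. Thus (1.2) holds for $V$ up to an error $O(n^{-J}+n^{2-k/4})$. Since $J$ and $k$ are arbitrary, it holds to all orders. ∎

## References

- [AL] M. Allard and S. Lahiry, *Critical phenomena in 2D Coulomb gas: Birth of a gap*, arXiv:2509.24529.
- [ACC] Y. Ameur, C. Charlier and J. Cronvall, *Free energy and fluctuations in the random normal matrix model with spectral gaps*, arXiv:2312.13904.
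- [AHM] Y. Ameur, H. Hedenmalm and N. Makarov, *Berezin transform in polynomial Bergman spaces*, Comm. Pure Appl. Math. 63 (2010).
- [AS] Y. Ameur and S.-M. Seo, *On bulk singularities in the random normal matrix model*, arXiv:1603.06761.
- [At] M. F. Atiyah, *Resolution of singularities and division of distributions*, Comm. Pure Appl. Math. 23 (1970).
- [BS] I. Benjamini and O. Schramm, *Recurrence of distributional limits of finite planar graphs*, Electron. J. Probab. 6 (2001).
- [B] S.-S. Byun, *Anomalous free energy expansions of planar Coulomb gases: multi-component and conformal singularity*, arXiv:2508.00316.
- [BHWY] S.-S. Byun, H. Hedenmalm, A. Wennman and E. Yoo, *Free energy expansion for determinantal Coulomb gases with general external potentials*, arXiv:2612.34400.
- [BKS] S.-S. Byun, N.-G. Kang and S.-M. Seo, *Partition functions of determinantal and Pfaffian Coulomb gases with radially symmetric potentials*, Comm. Math. Phys. 401 (2023).
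- [C] M. Christ, *On the $\bar\partial$ equation in weighted $L^2$ norms in $\mathbb C^1$*, J. Geom. Anal. 1 (1991).
- [De] H. Delin, *Pointwise estimates for the weighted Bergman projection kernel in $\mathbb C^n$, using a weighted $L^2$ estimate for the $\bar\partial$ equation*, Ann. Inst. Fourier 48 (1998).
- [D] G. V. Dunne, *Heisenberg–Euler effective Lagrangians: basics and extensions*, arXiv:hep-th/0406216.
- [JMP] B. Jancovici, G. Manificat and C. Pisani, *Coulomb systems seen as critical systems: finite-size effects in two dimensions*, J. Stat. Phys. 76 (1994).
- [KMMW] S. Klevtsov, X. Ma, G. Marinescu and P. Wiegmann, *Quantum Hall effect and Quillen metric*, Comm. Math. Phys. 349 (2017).
- [LS] T. Leblé and S. Serfaty, *Large deviation principle for empirical fields of log and Riesz gases*, Invent. Math. 210 (2017).
- [MM] X. Ma and G. Marinescu, *Holomorphic Morse Inequalities and Bergman Kernels*, Birkhäuser, 2007.
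- [MS] G. Marinescu and N. Savale, *Geometric quantization results for semi-positive line bundles on a Riemann surface*, arXiv:2310.14372.
- [Q] D. Quillen, *Determinants of Cauchy–Riemann operators over a Riemann surface*, Funct. Anal. Appl. 19 (1985).
- [S] B. Simon, *Functional Integration and Quantum Physics*, Academic Press, 1979.
- [W] X. Wang, *Canonical metrics on stable vector bundles*, Comm. Anal. Geom. 13 (2005).
- [ZW] A. Zabrodin and P. Wiegmann, *Large N expansion for the 2D Dyson gas*, arXiv:hep-th/0601009.
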